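# A subquadratic algorithm for approximating Euclidean shortest paths among polyhedral obstacles in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that finds a $(1+n^{-c})$-approximate shortest path between two points amid disjoint polyhedral obstacles in $\mathbb R^3$ in $O(n^{2-c})$ expected time. Here $n$ is the total complexity of the obstacles and $c>0$ is an absolute constant. No assumption is made on the number, shape or spread of the obstacles. To our knowledge, the best previous dependence on $n$ was the near-quadratic bound of Clarkson from 1987. Our approach is to show that, away from a few exceptional places, disjoint obstacles form layers of nearly parallel strips, in which distances are essentially planar.

## 1 Introduction

The Euclidean shortest path problem asks for a shortest route from $s$ to $t$ that avoids a set of obstacles. In the plane its complexity is now understood. Hershberger and Suri [19] obtained $O(n\log n)$ time. Inkulu, Kapoor and Maheshwari [20] combined wavefronts with corridors and announced $O(T+h\log h\log n)$ time, for $h$ obstacles and triangulation time $T$. The results of Wang [23] and Chan [12] together give the optimal bound $O(n+h\log h)$. In $\mathbb R^3$ the problem is NP-hard [11], and the question becomes how quickly a nearly shortest path can be found. This paper considers that question.

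The general algorithms discretize the obstacle edges and search a graph. Papadimitriou [21] gave the first fully polynomial approximation scheme, later refined in [14, 7]. Clarkson [15] obtained time $n^2\log^{O(1)}n$ for fixed precision, apart from a logarithmic dependence on the ratio of the longest edge to $|st|$. Har-Peled [18] built approximate shortest path maps from it.

Other bounds are known under restrictions. Agarwal, Sharathkumar and Yu [3] need time $O(n+h^4\log^{O(1)}h)$ for $h$ convex obstacles and fixed precision. Aleksandrov et al. [5] start from a tetrahedralization and depend on its geometry.

There are two natural reasons to expect quadratic time. A shortest path may bend $n$ times, so rounding its bends seems to require $n$ points on each of $n$ edges. Also, a convex decomposition of the free space may need $\Omega(n^2)$ cells [13].

In this paper, we obtain a $(1+n^{-c})$-approximation in $O(n^{2-c})$ expected time (Theorem 10.1). Consequently a $(1+\eta)$-approximation takes $O(n^{2-c}+\eta^{-O(1)})$ expected time. The constant $c$ is very small, and we do not try to optimize it. We assume a real RAM that can solve algebraic problems of constant size and draw random numbers.

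The saving comes from a theorem of Aronov and Sharir [6] on depth cycles of lines, which we use only in the analysis. Several other ideas are borrowed.

- Cutting space along triangles that pass completely through a cell goes back to Paterson and Yao [22].
- Lemma 2.2 adapts the hitting-set argument of Aingworth et al. [4].
- Step 3 of Lemma 6.1 passes from a cycle of triangles to a cycle of edges, as de Berg [9] does.

Section 2 gives definitions and the tools we cite, and Section 3 outlines the algorithm. Section 4 builds a coarse graph. Sections 5, 6 and 7 solve small subproblems in subquadratic time. Section 8 combines the solutions, and Section 9 extracts the path. The running time is analyzed in Section 10, and Section 11 concludes.

## 2 Definitions and Properties

The input is a set $\mathcal T$ of $n$ triangles. Any two are disjoint or meet in a common vertex or edge, and each edge lies on at most two triangles. The triangulated boundaries of disjoint polyhedra have this form.

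For a set $\mathcal L$ of triangles, $d_{\mathcal L}(p,q)$ is the infimum of the lengths of paths from $p$ to $q$ that avoid $\mathcal L$. We write $d=d_{\mathcal T}$. We work in the completion of this metric space and call its paths **free**. Thus a point of a triangle is taken on one of its two **sides**, and a point of an edge is taken in one of the wedges around that edge. An edge together with a wedge is a **rail**.

There are $3n$ rails and $2n$ sides, and each of them is convex and free. A shortest path is polygonal, bends only on rails, and meets each rail in a connected set. A free path can be pushed off the triangles at arbitrarily small cost.

Throughout, $n$ is large and $\varepsilon=n^{-a}$ for a small constant $a>0$. The notation $\tilde O$ hides powers of $\log n$. The exponents in $\mathrm{poly}(\cdot)$ and $\varepsilon^{-O(1)}$ are absolute constants. Distance in a weighted graph $G$ is written $d_G$.

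**Chambers.** Let $U$ be an open cube. A triangle is a **slicer** of $U$ if it meets $U$ but none of its edges does. The slicers cut $U$ into **chambers**. A point on a slicer belongs to the chamber that its side faces. A chamber $C$ is **active** if an edge meets it, and $\mathcal T_C$ is the set of triangles having such an edge.

**Lemma 2.1.** *Let $C$ be a chamber of $U$.*

1. *$C$ is convex and is bounded by at most eight slicers. No triangle outside $\mathcal T_C$ meets its interior. A free path in $U$ stays in one chamber.*
2. *If $C$ is active, every point of $C$ is joined to a rail by two free segments in $C$. They can be found in $O(|\mathcal T_C|)$ time.*
3. *Let $\mathcal L\subseteq\mathcal T_C$ and $p,q\in C$. If the ball of radius $d_{\mathcal L}(p,q)$ about $p$ lies in $U$, then a shortest $\mathcal L$-free path from $p$ to $q$ lies in $C$.*

**Proof.** Inside $U$, each slicer coincides with a plane and is disjoint from all other triangles. The slicers bounding $C$ cut off disjoint caps, each containing a corner of $U$. Any other triangle meets $U$ in a convex set, which lies in one chamber. This gives (1).

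For (2), walk toward a point of an edge in $C$. On hitting a triangle, walk along its side to one of its edges in $C$. For (3), all bends of the path lie in the convex set $C$. ∎

**Hubs.** A path may be inaccurate at places near many rails or sides, because these places can be bypassed cheaply.

**Lemma 2.2.** *Let $G$ be a graph with $O(n)$ distinguished vertex sets, called hubs. Suppose that two vertices of a hub are at $G$-distance at most $1+\varepsilon$ times their Euclidean distance. Let $p_0,\dots,p_N$ be vertices, with $N\le\mathrm{poly}(n)$, and let $w_j\ge|p_jp_{j+1}|$. Suppose that each step $j$ is of one of two kinds.*

- *Good: $d_G(p_j,p_{j+1})\le w_j$.*
- *Crowded: for some $\rho\le\varepsilon$ from a fixed set of $O(1)$ values, $d_G(p_j,p_{j+1})\le\rho$, and $\Omega(n\rho/\varepsilon)$ hubs have a vertex within distance $\rho$ of $p_j$, both in $G$ and in space.*

*Then $d_G(p_0,p_N)\le(1+\varepsilon)\sum_jw_j+O(\varepsilon\log n)$.*

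**Proof.** For each $\rho$, random sampling shows that some $O((\varepsilon/\rho)\log n)$ hubs include one of the nearby hubs of every crowded step with that value. Label each crowded step by $\rho$ and such a hub.

Follow the sequence. At a crowded step $j$, let $j'$ be the last step with the same label, and travel through the hub to $p_{j'+1}$. This costs at most $(1+\varepsilon)|p_jp_{j'}|+O(\rho)$. Each label is used at most once. ∎

**Known results.** We use the following.

**(T1) Brute force** [21, 14]. Given $k$ triangles, points $p,q$, a radius $r$ and a tolerance $\eta$, in time $\mathrm{poly}(k,r/\eta)$ we can find a free path of length at most $\min(d(p,q),r)+\eta$, or correctly report that $d(p,q)>r$. One cuts the rails within distance $r$ of $p$ into intervals of length $\Theta(\eta/k)$, and joins two intervals when some free segment connects them.

**(T2) Spanners.** A Euclidean $(1+\varepsilon)$-spanner of $N$ points in $\mathbb R^3$ can be built in $\tilde O(N/\varepsilon^3)$ time [10]. For $k$ noncrossing segments in the plane, a $(1+\varepsilon)$-spanner of the obstacle-avoiding distances between endpoints can be built in $\tilde O(k/\varepsilon)$ time [15].

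**(T3) Hopsets** [16]. Fix $\xi>0$. To a graph with $N$ vertices and $M$ arcs we can add $\tilde O(N^{1+\xi})$ arcs, in expected time $\tilde O(MN^\xi)$, without decreasing distances. Afterwards every distance is approximated within $1+\varepsilon$ by a path of at most $\beta=\varepsilon^{-O(1)}$ arcs. We use one absolute value of $\xi$. Taking the union of $O(\log n)$ runs makes the failure probability polynomially small in $n$.

**(T4) Neighborhood covers** [8]. For a weighted graph and a radius $R$, in near-linear time we can find clusters of diameter $\tilde O(R)$ such that each vertex lies in $\tilde O(1)$ clusters. Each vertex also receives a *home* cluster that contains its ball of radius $R$.

**(T5) Ray shooting** [2]. After $O(n^{1.1})$ preprocessing of $\mathcal T$, the first triangle hit by a ray can be found in $O(n^{0.8})$ time.

**(T6) Biclique covers** [1, Appendix A]. For a fixed semi-algebraic relation there is $c_0>0$ such that the related pairs among $k$ objects can be listed as a union of bicliques in expected time $O(k^{2-c_0})$. Routing each biclique through one extra vertex gives the strongly connected components of the relation, in topological order, within the same time.

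**(T7) Depth cycles** [6]. Fix a generic direction $u$. A *depth cycle* is a cyclic sequence of edges in which each edge passes below the next when viewed along $u$. There are $\tilde O(n^{3/2})$ *cut points* on the edges of $\mathcal T$ such that every depth cycle has an edge with a cut point between its two crossings, inclusive. This is Theorem 2.1 of [6], applied to arbitrarily small perturbations of the supporting lines.

## 3 Algorithm Outline

Until Section 10 we assume $d(s,t)\le1$ and seek a free path with additive error $O(\varepsilon\log n)$. We may assume that $s$ and $t$ lie off the obstacles. We then add two disjoint triangles of negligible size, so that $s$ and $t$ become midpoints of edges.

The constants $b$, $m$ and $a$ are chosen in this order in Section 10. We set
$$\delta=\varepsilon^{-7}/n,\qquad D=\Theta(\delta/\varepsilon^2),\qquad R_i=n^{b-1}\varepsilon^{-11i}\quad(0\le i\le 2m).$$
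The algorithm has four stages.

1. Build a graph $H$ using points at spacing $\delta$ on the rails. It has subquadratic size, but it loses $O(D)$ at each rail that a path approaches. It is therefore too inaccurate on its own.
2. Cover $H$ by clusters, and attach to each cluster a list of nearby triangles. Clusters with very long lists are left to Lemma 2.2.
3. For a short list, build a local graph that approximates distances among the listed triangles. For almost all lists this is polynomially faster than a fine discretization.
4. Find a shortest path in the union of $H$ and the local graphs. Local graphs ignore unlisted triangles, so we check the path by ray shooting and repair it.

## 4 Data Structures

### 4.1 The skeleton

This construction is used both globally and locally. Its input is a set of $k$ triangles, a cube $Q_0$ of side $\Lambda$, and a spacing $\delta\le\varepsilon^2\Lambda$, with $\Lambda/\delta\le\mathrm{poly}(n)$. In this subsection $d$ refers to these $k$ triangles.

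Consider the octree of $Q_0$, down to the first side length that is at most $\delta/20$. For a cube $Q$ of side $h$, let $Q^*$ be the concentric open cube of side $3h$. The chambers of $Q^*$ are said to have **level** $h$. Fix a level $h_1\in[100\delta/\varepsilon,200\delta/\varepsilon]$.

Clip each rail to $Q_0^*$ and divide it into the fewest equal intervals of length at most $\delta$. The midpoints are the **rail points**. Rail points $p\in Q_0$ and $q$ form a **near pair** if $d(p,q)\le2\delta/\varepsilon$. If $Q$ is the cube of side $h_1$ containing $p$, then a shortest path between them lies in one active chamber of $Q^*$. We call it the chamber of the pair.

**Lemma 4.1.** *In time $\tilde O(k\Lambda/(\delta\varepsilon^6))$ we can construct all active chambers and a graph $S$, the skeleton. The arcs of $S$ are free paths with $O(1)$ segments, and include the segments between consecutive points of each rail. The active chambers of level $h$ satisfy $\sum|\mathcal T_C|=O(k\Lambda/h)$.*

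*Let $\gamma$ be a free path of length $\ell$ between rail points, parametrized by length and contained in the concentric cube of side $\Lambda/2$. Then there are rail points $p_0=\gamma(0),\dots,p_N=\gamma(\ell)$ and times $0=\tau_0\le\dots\le\tau_N=\ell$ such that:*

- *$N=O(1+\varepsilon\ell/\delta)$ and $d(p_j,\gamma(\tau_j))=O(\delta)$;*
- *for each $j$, either $p_j,p_{j+1}$ is a near pair, or $d_S(p_j,p_{j+1})\le(1+O(\varepsilon))(\tau_{j+1}-\tau_j)+O(\delta)$.*

**Proof.** *Construction.* If $Q'$ is a child of $Q$, each chamber of $Q'^*$ lies in one chamber of $Q^*$, its parent. From the top down, we generate the children of active chambers only.

The children of $C$ in $Q'^*$ are cut out by the triangles of $\mathcal T_C$ that slice $Q'^*$. Slicers that separate the corners of the cube in the same way are linearly ordered. Sorting $O(1)$ lists therefore produces the children, distributes the triangles among them, and supports point location. An edge meets $O(\Lambda/h)$ enlarged cubes of level $h$. This gives the bound on $\sum|\mathcal T_C|$, and shows that $O(k\Lambda/\delta)$ chambers are generated.

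Call a generated inactive chamber a **void cell**. It is convex and free. In a void cell of level $h$, place one node in each of its nonempty intersections with a grid of side $\varepsilon h$. A node lies in $\tilde O(1)$ void cells, which we find by descending the hierarchy. For each void cell, add a spanner (T2) on all nodes lying in it.

Finally, join each node of a void cell $W$ of level at most $\delta$ to a rail point, its *owner*, by a free path of length $O(\delta)$. Let $C$ be the parent of $W$. If a triangle of $\mathcal T_C$ bounds $W$, walk to that triangle and along it to an edge in $C$. Otherwise $W$ is the only child of $C$ in its cube, and we can afford Lemma 2.1(2).

*Paths far from the rails.* Let $\operatorname{dist}(x)$ be the distance from a point $x$ of $\gamma$ to the nearest rail, and suppose $\operatorname{dist}(x)\ge\delta$. At each level, take the octree cube containing $x$ and the chamber of its enlargement that contains $x$. At the top level this chamber is active, since it contains $\gamma(0)$. At the bottom level it is inactive, by Lemma 2.1(2).

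Let $W(x)$ be the highest inactive one, and let $h(x)$ be its level. Then $W(x)$ is a void cell. Every free path from $x$ of length less than $h(x)$ stays in $W(x)$, and
$$h(x)\le\operatorname{dist}(x)\le21h(x).$$

Suppose $\operatorname{dist}\ge\delta$ on $\gamma[\alpha,\omega]$, with equality at both ends. Start at $x_0=\gamma(\alpha)$. Obtain $x_{j+1}$ by advancing $h(x_j)/2$ along $\gamma$, stopping at $\gamma(\omega)$. Let $y_j$ be a node of $W(x_j)$ within $O(\varepsilon h(x_j))$ of $x_j$.

Since $h(x_{j+1})\le22h(x_j)$, a free path of length less than $h(x_j)$ joins $x_j$ to $y_{j+1}$. Hence both $y_j$ and $y_{j+1}$ lie in $W(x_j)$, and its spanner joins them. Also $\sum h(x_j)\le2(\omega-\alpha)+O(\delta)$. So the owners of the first and last nodes are at $S$-distance at most $(1+O(\varepsilon))(\omega-\alpha)+O(\delta)$.

*Choice of points.* Call a time $\tau$ close if $\operatorname{dist}(\gamma(\tau))\le\delta$. From a close time $\tau$, put $\tau'=\min(\ell,\tau+\delta/\varepsilon)$.

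- If $\tau'$ is close, go there and choose a rail point within $2\delta$ of $\gamma(\tau')$, taking $\gamma(\ell)$ at the end.
- Otherwise, let $(\alpha,\omega)$ be the maximal interval of non-close times containing $\tau'$. Go to $\alpha$ and then to $\omega$, using the two owners above.

Each round but the last advances by at least $\delta/\varepsilon$, and every step other than those from $\alpha$ to $\omega$ is a near pair. ∎

### 4.2 The coarse graph

Rotate the input at random. Build the skeleton of $\mathcal T$ with $\delta=\varepsilon^{-7}/n$, in a cube of side $20$ centered at $s$. Both $s$ and $t$ are rail points. It remains to connect near pairs, for now only roughly.

**Lemma 4.2.** *In expected time $\tilde O(n^2\sqrt\varepsilon)$ we can extend the skeleton to a graph $H$ whose arcs are free paths with $O(1)$ segments, and which has the following property. Let $\gamma$ be a free path of length $\ell$ between rail points that stays within distance $5$ of $s$. There are rail points $p_0=\gamma(0),\dots,p_N=\gamma(\ell)$, at most two on any rail, and times $0=\tau_0\le\dots\le\tau_N=\ell$ with*
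$$d(p_j,\gamma(\tau_j))\le D,\qquad d_H(p_j,p_{j+1})\le(1+O(\varepsilon))(\tau_{j+1}-\tau_j)+O(D).$$

**Proof.** Call an edge *flat* if its height changes at a rate less than $\varepsilon$ per unit length. The expected number of flat edges is $O(\varepsilon n)$. Almost surely no triangle is vertical, and no vertical line meets three edges, or a vertex and an edge, except for edges meeting it at their common vertex.

*Construction.* Let $C$ be an active chamber of level $h_1$. Its *floor* is its facet on the bottom of the cube, if there is one. Decompose the floor into trapezoids, respecting the traces of the triangles.

The **sites** of $C$ are its rails, the sides of the triangles of $\mathcal T_C$, the sides of slicers facing $C$, and the trapezoids, all clipped to $C$. There are $O(|\mathcal T_C|)$ sites, each convex and of diameter $O(h_1)$. For a point $x$ of $C$, let $\psi(x)$ be the site on which the downward ray from $x$ lands.

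We link each rail to the sides it borders. We also link two sites that share a boundary segment on the floor and are not separated there by a triangle. Finally, for each rail $e$ whose wedge contains the downward direction, we link $e$ to $\psi(x)$ for the following points $x$.

- If $e$ is not flat, $x$ is infinitesimally above the lowest point of $e\cap C$.
- If $e$ is flat, divide $e\cap C$ at its crossings with all other edges in the vertical projection, and take one point $x$ in each interval.

Give each site an *owner*, a rail point joined to it by $O(1)$ free segments of total length $O(h_1)$. This takes constant time for a site that touches a triangle of $\mathcal T_C$. Only $O(1)$ sites do not, and for them we use Lemma 2.1(2). Each link becomes an arc of $H$ between the two owners, of length $O(h_1)$.

*Running time.* The skeleton takes $\tilde O(\varepsilon n^2)$ time. The number of rays is $M=O(n/\delta+\varepsilon n^2)=O(\varepsilon n^2)$ in expectation.

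Vertical rays among $g$ noncrossing triangles can be answered in logarithmic time after $\tilde O(g^2)$ preprocessing. To do so, store in persistent search trees the triangles above each face of the projected arrangement. Splitting $\mathcal T$ into groups of size $g=\min(n,\sqrt M)$ answers all rays in $\tilde O(n\sqrt M+M)$ time.

*Connecting a near pair.* A *descent* is a free path in $C$ whose height decreases at rate at least $\varepsilon$. Its length is $O(h_1/\varepsilon)$.

As a point $x$ moves generically, $\psi(x)$ changes in two ways. Either it passes to a site at most two links away, or the ray grazes a rail $e'$ at a point $x'$. In the second case $\psi$ jumps between a side bordering $e'$ and $\psi(x')$.

*Claim.* Let $x$ lie on a rail $e$ whose wedge contains the downward direction, and suppose that the ray from $x$ meets no other edge. Then $e$ is connected to $\psi(x)$ by links. Every site used is within distance $O(h_1)$ of a point reachable from $x$ by a descent.

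If $e$ is flat, slide $x$ to the chosen point of its interval. No grazing occurs, all sites met are within $O(h_1)$ of $x$, and the last one is linked to $e$.

If $e$ is not flat, slide $x$ down to the bottom of $e\cap C$, where the landing site is linked to $e$. Each grazed point $x'$ is lower than $x$ and is reachable from $x$ by a descent. We bridge the jump by applying the claim to $x'$. This is an induction on the number of points lower than $x$ at which two edges cross in projection. The claim follows.

Now take a shortest path between a near pair with chamber $C$, and push it into general position. Close to either end, $\psi$ is a side bordering the end rail, or is connected to that rail by the claim. Follow $\psi$ along the path, and bridge every jump by the claim. Passing to owners, we obtain a sequence of rail points joining the pair. Consecutive points are at $H$-distance $O(h_1)$, and all are within distance $O(h_1/\varepsilon)=O(\delta/\varepsilon^2)$ of the pair.

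Insert these sequences into the sequence of Lemma 4.1, giving inserted points the time of the preceding point. Then scan the result. From the current point, jump to the last point on the same rail, and continue with the next point. A jump between times $\tau$ and $\tau'$ has $H$-length at most $\tau'-\tau+2D$. Each rail now occurs at most twice. ∎

## 5 Shortest Distance Computations in a Bundle

Let $C$ be an active chamber of $Q^*$, of level $h=h_1$, in a skeleton with spacing $\delta$. Put $k=|\mathcal T_C|$. We call $C$ a **bundle** if it contains no vertex and every edge meeting it makes an angle at most
$$\theta=\varepsilon^2/(k\beta)$$
with its first edge. Here $\beta$ is the hop bound of (T3).

Take the center of $Q$ as the origin, with the $x$-axis parallel to the first edge. The *section* is the intersection of $\mathcal T_C$ with the plane $x=0$, clipped to $Q^*$. It consists of noncrossing segments.

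**Lemma 5.1.** *Let $p,q$ be points on rails of a bundle, within distance $h$ of the origin. Let $\ell_\perp$ be the distance between their rails in the section, and let $\ell_\parallel=|x(p)-x(q)|$. Then*
$$\Big|\min\big(d_{\mathcal T_C}(p,q),\,h/4\big)-\min\big((\ell_\perp^2+\ell_\parallel^2)^{1/2},\,h/4\big)\Big|=O(k\theta h).$$

**Proof.** For $0<\lambda\le1$, let $\mathcal T_\lambda$ be the image of $\mathcal T_C$ under $(x,y,z)\mapsto(x/\lambda,y,z)$. Let $\mathcal T_0$ be the product of the section with the $x$-axis. Inside the ball of radius $3h/2$, this family has no vertices and its triangles never collide. A point that follows a rail, keeping its $x$-coordinate, moves at speed $O(\theta h)$.

Let $p$ and $q$ move in this way, and let $f(\lambda)$ be the minimum of $h/4$ and their distance in $\mathcal T_\lambda$. The two quantities in the statement are $f(1)$ and $f(0)$. The function $f$ is continuous, because nearby members of the family are related, in the relevant region, by homeomorphisms whose bi-Lipschitz constants tend to $1$.

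Suppose $f(\lambda)<h/4$. A shortest path meets each rail in a point or a segment. Break it at the $O(k)$ ends of these contacts. Each piece runs along a rail, crosses a side between two of its rails, or has its interior off the triangles. Each of these situations persists when the break points follow their rails for a sufficiently short time. Hence
$$f(\lambda')\le f(\lambda)+O(k\theta h)\,|\lambda'-\lambda|$$
for all $\lambda'$ near $\lambda$. This is trivial when $f(\lambda)=h/4$. A continuous function with this property is $O(k\theta h)$-Lipschitz. ∎

**Lemma 5.2.** *For a bundle, in expected time $k^{1+\xi}\varepsilon^{-O(1)}$ we can build a graph whose arcs are at least as long as the distances between their ends. It joins every near pair $p,q$ with this chamber by a path of weight at most $(1+O(\varepsilon))d(p,q)+O(\delta)$.*

**Proof.** Build the planar spanner (T2) of the section, and add a hopset (T3). On each rail, place nodes at the points within distance $h$ of the origin whose $x$-coordinate is a multiple of $\delta/\beta$. There are $O(\beta/\varepsilon)$ per rail. Join consecutive nodes and rail points along each rail.

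Consider a planar arc of weight $w$ and two nodes, one on each of its two rails, whose $x$-coordinates differ by $\ell_\parallel$. If $(w^2+\ell_\parallel^2)^{1/2}\le h/5$, join the nodes by an arc of weight $(w^2+\ell_\parallel^2)^{1/2}+\delta/\beta$. The error in Lemma 5.1 is $O(\varepsilon\delta/\beta)$. So this weight is at least the distance among $\mathcal T_C$, and by Lemma 2.1(3) it is at least the true distance.

A near pair has $p\in Q$ and $d(p,q)\le h/50$. Take a planar path between their rails with at most $\beta$ arcs and length at most $(1+O(\varepsilon))\ell_\perp$. Distribute the displacement from $x(p)$ to $x(q)$ over its arcs in proportion to their weights, and round to nodes. All these points are within distance $h$ of the origin. Rounding costs $O(\delta/\beta)$ per arc, so Lemma 5.1 gives the bound. ∎

## 6 Layers

In this section and the next, $\mathcal L\subseteq\mathcal T$ is a set of $k\le K$ triangles. Each has a **designated edge** that meets the ball $B(o,r)$. We assume that $K\le n$ and that $K$ exceeds a sufficiently large fixed power of $1/\varepsilon$. Put $\varphi=K^{-3}$.

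We choose new coordinates. Take a designated edge $e_1$. If another designated edge $e_2$ makes an angle at least $\varphi$ with it, let the vertical direction be normal to both. Otherwise choose it arbitrarily. Write $\bar v$ for the horizontal part of a vector $v$, and $z(v)$ for its vertical component.

Let $U$ be the closed cube of side $100r$ centered at $o$. Write $T\to T'$ if there are points $p\in T\cap U$ and $q\in T'\cap U$ with
$$z(q-p)\ge\varepsilon|\bar q-\bar p|.$$
The **layers** are the strongly connected components of this relation. They can be found by (T6). Triangles that meet in $U$ belong to the same layer.

We call $\mathcal L$ **tame** if $U$ contains none of its vertices and, in each layer, all edges meeting $U$ are within angle $2K^{-2}$ of the first designated edge of that layer. Given the layers, this can be tested in linear time.

For the analysis, fix a generic $K^{-8}$-net of $O(K^{16})$ directions. The **special points** are the vertices of $\mathcal T$ and the cut points (T7) for all net directions. There are $\tilde O(n^{3/2}K^{16})$ of them.

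**Lemma 6.1.** *If no special point on an edge of $\mathcal L$ lies in $B(o,K^{12}r)$, then $\mathcal L$ is tame.*

**Proof.** By hypothesis, the edges of $\mathcal L$ form no depth cycle in a net direction with all its crossings in this ball. Also, the ball contains no vertex. Hence two edges of one triangle that both meet $B(o,K^7r)$ make an angle $O(K^{-5})$.

Join two triangles when their designated edges make an angle less than $\varphi$, and call the connected components *classes*. Designated edges in one class are within angle $K\varphi=K^{-2}$. It therefore suffices to show that each layer lies in one class. We may assume that there are several classes, so $e_2$ exists. Put $\nu=K^{-4}$.

*Step 1. Every designated edge has slope at most $\nu$.*

Suppose $e_3$ does not. Let $e_i$ have unit direction $d_i$ and pass through $x_i\in B(o,r)$. Then $\Delta=|\det(d_1,d_2,d_3)|=\Omega(K^{-7})$.

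Choose signs and put $u=\pm d_1\pm d_2\pm d_3+u'$, where $|u'|<\Delta/2$ and $u$ has a net direction. The crossing of $e_1$ and $e_2$ along $u$ is the solution of
$$x_1+\tau_1d_1+\tau u=x_2+\tau_2d_2.$$
By Cramer's rule it lies within $O(K^7r)$ of $o$, and
$$\tau=\det(d_1,d_2,x_2-x_1)/\det(d_1,d_2,u).$$
The numerator is nonzero, since the edges do not meet there. So the sign given to $d_3$ decides which of $e_1,e_2$ is above. The other two signs likewise decide the other two pairs. Some choice of signs gives a depth cycle, a contradiction.

*Step 2. Triangles of different classes are separated by an almost horizontal plane.*

Put $\hat T=T\cap B(o,K^7r)$. If $T,T'$ are in different classes, then $\hat T$ and $\hat T'$ are disjoint, since a common edge would be within angle $O(K^{-5})$ of both designated edges. Take a plane that strictly separates them.

This plane passes within $r$ of $o$ and misses both designated edges inside the ball. So it makes an angle $O(K^{-7})$ with each. These edges have slope at most $\nu$ and make an angle at least $\varphi$. Hence the plane has slope $O(\nu/\varphi)=O(1/K)$, which is much less than $\varepsilon$.

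Write $T\prec T'$ if $\hat T$ is the lower set. Then every upward line of slope $\Omega(\varepsilon)$ that meets both sets meets $\hat T$ first. Along any such direction the designated edges cross within $O(K^3r/\varepsilon)$ of $o$. Thus $\prec$ is well defined and antisymmetric. For triangles of different classes, $T\to T'$ implies $T\prec T'$.

*Step 3. If $T\to T'$ within one class, $F$ is in another class, and $F\prec T$, then $F\prec T'$.*

Suppose instead that $T'\prec F$. We first find a net direction along which $T'$ is above $T$.

Let the $x$-axis be the horizontal projection of the designated edge of $T'$. Choose net directions $u^+,u^-$ of the form $(x,\pm1,z)$, with $|x|\le\varepsilon/100$ and $\varepsilon/40\le z\le\varepsilon/20$. Choose them to make an angle $\Omega(\varepsilon)$ with the planes of $T$, $T'$ and $F$. This is possible because three sufficiently narrow bands cover only a small part of each allowed range. The plane $P$ spanned by $u^\pm$ has the form $x=\alpha y+\alpha'z$ with $|\alpha|,|\alpha'|\le1$. Let $\Gamma\subset P$ be the convex cone spanned by $u^\pm$.

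We use two vectors of the form $q-p$, with $p\in T$ and $q\in T'$ both within $O(K^3r)$ of $o$.

- The vector $v_1$ witnesses $T\to T'$. It satisfies $z(v_1)\ge\varepsilon|v_1|/2$.
- For $v_2$, take the points where the designated edges of $T$ and $T'$ cross that of $F$ in the vertical projection. Here $p$ is above $F$ and $q$ is below it. So $z(v_2)<O(\nu)|\bar v_2|$ and $|y(v_2)|=\Omega(\varphi)|\bar v_2|$.

In each case we slide $q$ within $T'$, toward one of the two distant ends of its designated edge, until $q-p\in P$. The direction of motion is within angle $O(\nu)$ of the $x$-axis. So the $y$- and $z$-components of $v_i$ change by $O(\nu|v_i|)$.

The new $v_1$ satisfies $z\ge\varepsilon|y|/6$, so it lies in $\Gamma$. The new $v_2$ lies outside $\Gamma$. Indeed, if originally $z(v_2)\le-|\bar v_2|$, then its $z$-component stays negative. Otherwise $|v_2|=O(|\bar v_2|)$, and afterwards $z\le O(\nu/\varphi)|y|$ with $y\ne0$.

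The segment between the two new vectors meets the boundary of $\Gamma$. By convexity of $T$ and $T'$, there are $p\in T$ and $q\in T'$, within $O(K^3r)$ of $o$, such that $q-p$ is a nonnegative multiple of some $u\in\{u^+,u^-\}$.

If $p=q$, then $T$ and $T'$ share an edge through this point. In the vertical projection that edge crosses the designated edge of $F$ within $O(K^6r)$ of $o$. It would be both above and below $F$ there, which is impossible. So $T'$ is strictly above $T$ on some line of direction $u$. As the two triangles do not cross, $T$ is nowhere strictly above $T'$ along $u$.

Project along $u$. For each two of $T,T',F$ we have a point common to their projections: the image of $p$, and two crossings of designated edges. Let $\Theta$ be the convex hull of these three points. By the choice of $u$, the parts of the three planes over $\Theta$ lie within $O(K^3r/\varepsilon^2)$ of $o$, and hence inside $B(o,K^7r)$. Over $\Theta$, therefore, $F$ is below $T$ and $T'$ is below $F$. No point of $\Theta$ lies in all three projections, and in particular $\Theta$ is a nondegenerate triangle.

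Each projection contains one side of $\Theta$, misses the opposite corner, and has no vertex in $\Theta$. So it is obtained from $\Theta$ by cutting off that corner along a single edge. The three projections do not cover $\Theta$, since otherwise the Knaster–Kuratowski–Mazurkiewicz lemma would give a common point. The uncovered part is thus a triangle bounded by one edge of each of $F,T,T'$. These three edges form a depth cycle along $u$, a contradiction.

*Step 4. Each layer lies in one class.*

Otherwise some closed walk of $\to$ visits several classes. Divide it cyclically into maximal runs within one class, and let $T_1,\dots,T_l$ be the last triangles of the runs. By Step 2, $T_j$ precedes the first triangle of the next run under $\prec$. Repeated use of Step 3 gives $T_j\prec T_{j+1}$, with indices modulo $l$. The designated edges then contain a depth cycle along a nearly vertical net direction. This is again a contradiction. ∎

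## 7 Local Graphs

**Lemma 7.1.** *There is an absolute constant $c_1>0$ with the following property. Let $X$ be a set of points on rails of $\mathcal L$ in $B(o,r)$, and let $\varepsilon^{22}r\le E\le\varepsilon r$. We can build a graph $G_X$ containing $X$ such that, for distinct $p,q\in X$:*

1. *$d_{G_X}(p,q)\ge E$ and $d_{G_X}(p,q)\ge\min(d_{\mathcal L}(p,q),r)$;*
2. *if $d_{\mathcal L}(p,q)\le r$, then $d_{G_X}(p,q)\le(1+O(\varepsilon))d_{\mathcal L}(p,q)+O(E)$.*

*The expected time is $\tilde O(|X|)+kK^{1-c_1}\varepsilon^{-O(1)}$ if $\mathcal L$ is tame, and $\mathrm{poly}(K,|X|)$ otherwise.*

**Proof.** If $\mathcal L$ is not tame, apply (T1) to every pair with tolerance $E$, and add $E$ to each length found. Now suppose that $\mathcal L$ is tame.

*Groups.* Let $g=\lceil K^\kappa\rceil$, for a small absolute constant $\kappa$. List the layers in topological order. Make each layer with more than $g$ triangles a **group** by itself. Pack consecutive remaining layers greedily into groups of at most $2g$ triangles. This gives $O(K/g)$ groups, numbered from $0$.

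We will use a skeleton with spacing $\delta'=\varepsilon Eg/K$, so that its level $h_1$ is $\Theta(Eg/K)$. Put $\zeta=10h_1$. Clip all triangles to $U$, and translate group $j$ upward by $j\zeta$, together with its points of $X$. Call the result $\mathcal L'$. The largest translation is $O(E)$.

*The translation almost preserves distances.* For $j\ge1$ and $x$ in the horizontal plane, define
$$f_j(x)=\min_p\big(z(p)+\varepsilon|x-\bar p|\big)-\iota,$$
where $p$ ranges over the clipped triangles of the groups $j,j+1,\dots$, and $\iota>0$ is sufficiently small. These functions are $\varepsilon$-Lipschitz and nondecreasing in $j$. The groups from $j$ on lie strictly above the graph $\Sigma_j$ of $f_j$. The earlier groups lie strictly below it, because no arc of $\to$ leads back to them. Thus each $\Sigma_j$ is free, and group $j$ lies in the slab between $\Sigma_j$ and $\Sigma_{j+1}$. The first and last slabs are unbounded.

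In $\mathcal L'$, consecutive slabs are separated by empty gaps of height $\zeta$. Translate each slab back, and collapse each gap vertically onto its surface $\Sigma_j$. This map is continuous and preserves free paths. It increases lengths by a factor at most $\sqrt{1+\varepsilon^2}$.

Conversely, take an $\mathcal L$-free path of length $\ell\le r$ from a point of $X$ in group $j$ to one in group $j'\ge j$. Break it at its last visits to $\Sigma_{j+1},\dots,\Sigma_{j'}$, which occur in this order. Confine the successive pieces to the slabs $j,\dots,j'$, by projecting vertically onto a bounding surface wherever a piece leaves its slab. The pieces stay free, keep their ends, and grow by a factor at most $\sqrt{1+\varepsilon^2}$. Translate them with their slabs, and join them vertically across the gaps. This gives an $\mathcal L'$-free path of length at most $(1+\varepsilon)\ell+O(E)$.

*The graph.* Build the skeleton of $\mathcal L'$ in the cube $Q_0$ of side $10r$ centered at $o$. The edges created by clipping lie outside $Q_0^*$. Different groups are at least $\zeta/(1+\varepsilon)$ apart, which exceeds the diameter of a chamber of level $h_1$. So each such chamber involves only one group.

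For each active chamber $C$ of level $h_1$ that is a bundle, add the graph of Lemma 5.2. For each other active chamber of that level, apply (T1) within $\mathcal T_C$, with radius $2\delta'/\varepsilon$ and tolerance $\delta'$, to all pairs of its rail points of which one lies in the octree cube. The paths found are free by Lemma 2.1(3), and we add them as arcs.

Attach each point of $X$ to the nearest rail point on its rail, by an arc whose weight is their distance plus $E$. Finally multiply all weights by $1+\varepsilon$.

Every arc dominates a distance in $\mathcal L'$. A graph path of weight less than $r$ from a point of $X$ therefore collapses to a free path in $U$ of no greater length. This proves (1).

For (2), apply Lemma 4.1 to the lifted path, extended to the attachment points. Each of its $O(1+\varepsilon\ell/\delta')$ steps is now approximated with factor $1+O(\varepsilon)$ and additive error $O(\delta')$. Since $\delta'\le E$, this proves (2).

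*Running time.* The layers take $O(kK^{1-c_0})$ time. Since $r/\delta'=(K/g)\varepsilon^{-O(1)}$, the skeleton and all bundles take $k(K/g)K^\xi\varepsilon^{-O(1)}$ time.

By tameness, every active chamber of a group with more than $2g$ triangles is a bundle. Any other chamber that is not a bundle contains two edges of the same small group at angle at least $\varepsilon^2/(2g\beta)$. There are $O(kg)$ pairs of edges in the same small group. Two edges at such an angle meet only $O(g\beta/\varepsilon^2)$ common enlarged cubes of level $h_1$. Each of these chambers has $O(g/\varepsilon)$ rail points and takes $\mathrm{poly}(g/\varepsilon)$ time.

Altogether they take $kg^{O(1)}\varepsilon^{-O(1)}$ time, where the exponent of $g$ does not depend on $\xi$. Choose $\kappa$ so that this power of $g$ is $O(\sqrt K)$, and put $\xi=\kappa/2$. Then $c_1=\min(c_0,\kappa/2,1/2)$ works. ∎

## 8 Clusters

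For $0\le i\le2m$, compute a cover (T4) of $H$ with radius $R_i$. Let $r_i=\tilde O(R_i)$ be its diameter bound, with $r_i\ge R_i$. From now on a cluster is identified with its set of rail points. Put
$$K_i=nr_{i+1}/\varepsilon,\qquad E_i=\varepsilon^{10}R_i.$$
For sufficiently small $a$ we have $n^b\le K_i\le n^{2b}$, $D\le E_0$ and $r_{2m}\le\varepsilon^2$.

A **core** is a nonempty cluster $X$ of the $i$-th cover, for an even $i<2m$. Fix a point $o\in X$, and let $X^+$ be the home cluster of $o$ in cover $i+1$. Then $X\subseteq X^+$, and $X^+$ contains every rail point within $H$-distance $R_{i+1}$ of $o$. Let $\mathcal L_X$ be the set of all triangles incident to an edge that carries a point of $X^+$. These lists are computed once for each cluster $X^+$.

Give each rail mass $1$, divided equally among its rail points, and let $\mu(X)$ be the mass of $X$. We call $X$ **heavy** if $|\mathcal L_X|>K_i$. We call it **cheap** if
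$$|\mathcal L_X|\le n^{3/m}\mu(X)/R_i.$$

**Lemma 8.1.** *Every rail point $p$ has an even $i<2m$ for which its home cluster in cover $i$ is cheap.*

**Proof.** Let $\mu_i$ be the mass of the $H$-ball of radius $R_i$ about $p$. Then $\Omega(1/n)\le\mu_0\le\mu_{2m}\le3n$. So some even $i<2m$ satisfies $\mu_{i+2}=O(n^{2/m})\mu_i$.

Let $X$ be the home cluster of $p$ in cover $i$, so that $\mu(X)\ge\mu_i$. Clipped rails have length $O(1)$. Hence each rail with a point in $X^+$ has mass $\Omega(R_i)$ within $H$-distance $r_{i+1}+R_i\le R_{i+2}$ of $p$. It follows that $|\mathcal L_X|=O(\mu_{i+2}/R_i)$. ∎

For each core $X$ that is cheap and not heavy, apply Lemma 7.1 with $\mathcal L=\mathcal L_X$, $r=r_{i+1}$, $K=K_i$ and $E=E_i$. Let $G$ be the union of $H$ and these graphs, each glued to $H$ along its set $X$ only.

**Lemma 8.2.** *$d_G(s,t)\le d(s,t)+O(\varepsilon\log n)$.*

**Proof.** Apply Lemma 4.2 to a shortest path from $s$ to $t$. There are $O(n)$ steps, of total $H$-length $O(1+nD)=O(\varepsilon^{-9})$. We process them in rounds.

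At the current point $p$, take $i$ and the core $X$ given by Lemma 8.1. Form a *block* from as many subsequent steps as have total $H$-length at most $R_i$. It ends at a point $q\in X$. Then take the next step, if there is one, directly in $H$.

Each round but the last consumes $H$-length more than $R_i$. Summing over rounds gives $\sum R_i=O(\varepsilon^{-9})$, and hence $\sum E_i=O(\varepsilon)$.

We apply Lemma 2.2 with the rails as hubs. Let $\tau$ denote the time spanned by a block or by a direct step.

- A direct step is good, with $w=(1+O(\varepsilon))\tau+O(D)$.
- Suppose $X$ is not heavy. We have $d_{\mathcal L_X}(p,q)\le d(p,q)\le\min(R_i,\tau+2D)$. By Lemma 7.1 the block is good, with $w=(1+O(\varepsilon))\tau+O(E_i)$.
- Suppose $X$ is heavy. At least $K_i/2$ rails have a point within $H$-distance $r_{i+1}$ of $p$. The block is crowded, with $\rho=r_{i+1}$ and $w=\tau+2D$.

The sum of all the values $w$ is at most $d(s,t)+O(\varepsilon)$. ∎

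## 9 Reporting the Path

Find a shortest path $\Pi$ from $s$ to $t$ in $G$, and report failure if its weight exceeds $2$. The path splits into arcs of $H$ and **local steps**. A local step joins two points $p,q$ of a core $X$ through $G_X$.

Since $\Pi$ is shortest, the weight $w$ of a local step is at most $d_H(p,q)\le r_i$. Lemma 7.1 then gives
$$w\ge d_{\mathcal L_X}(p,q)\qquad\text{and}\qquad w\ge E_i.$$
In particular there are at most $n$ local steps. However, $w$ may be smaller than $d(p,q)$.

For each local step, put $\rho=c_2r_i$, where $c_2$ is a sufficiently large constant, and $J=\lceil n\rho/\varepsilon\rceil$. Run the following procedure from $p$ to every $v\in X^+$.

**Procedure** PROBE$(p,v)$

1. Let $\mathcal M$ be the set of triangles incident to the edges of $p$ and $v$.
2. Apply (T1) to $\mathcal M$, with radius $\rho$ and tolerance $\varepsilon/n$. If it reports a distance greater than $\rho$, stop.
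3. Push the path into general position and trace it by ray shooting (T5). If it is free, record it and stop.
4. Otherwise, record its prefix up to the first triangle hit, and add that triangle to $\mathcal M$. Return to line 2, unless $J$ triangles have been added.

Every recorded path is free. Since $d_{\mathcal M}\le d$, a probe with $d(p,v)\le\rho$ has one of two outcomes. It records a path to $v$ of length at most $d(p,v)+\varepsilon/n$, or it records paths of length at most $2\rho$ to $J$ different sides.

Let $G^*$ consist of $H$, the recorded paths, and, for each side, a spanner (T2) on the ends of recorded paths that lie on it. A rail point is counted on a side that its rail borders. All arcs of $G^*$ are explicit free paths. The algorithm outputs a shortest path from $s$ to $t$ in $G^*$.

**Lemma 9.1.** *$d_{G^*}(s,t)\le(1+\varepsilon)d_G(s,t)+O(\varepsilon\log n)$.*

**Proof.** We apply Lemma 2.2 to the steps of $\Pi$, with the sides as hubs. Arcs of $H$ are good.

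Consider a local step from $p$ to $q$ of weight $w$, and assign it the value $w+\varepsilon/n$. These additions total at most $\varepsilon$. Recall that $d_H(p,q)\le r_i$. If some probe from $p$ reaches $J$ sides, the step is crowded, with parameter $2\rho$.

Assume that no probe does. Then every $v\in X^+$ with $d(p,v)\le\rho$ is reached. If $d(p,q)\le w$, the step is good. It remains to treat the case
$$d_{\mathcal L_X}(p,q)\le w<d(p,q)\le r_i.$$

Let $C$ be the chamber containing $p$ in the cube of side $4r_i$ centered at $p$. It also contains $q$. By Lemma 2.1(3), a shortest path from $p$ to $q$ among the triangles $\mathcal L_X\cap\mathcal T_C$ lies in $C$. This path is too short to be free. After a small push, it therefore hits a triangle of $\mathcal T_C\setminus\mathcal L_X$.

Follow it to the first such triangle, and continue along that side to an edge in $C$ and then to a rail point $v$. We obtain a free path $\gamma$ of length $O(r_i)$ from $p$ to $v$. Since the triangle is not listed, $v\notin X^+$.

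Apply Lemma 4.2 to $\gamma$, and let $p_j$ be the first point of the sequence outside $X^+$. Then
$$R_{i+1}<d_H(o,p_j)=O(r_i+jD).$$
Hence $j=\Omega(R_{i+1}/D)=\Omega(nR_i/\varepsilon^2)$, which exceeds $6J$.

The points $p_0,\dots,p_{j-1}$ belong to $X^+$ and are within distance $O(r_i)\le\rho$ of $p$. So the probes reach all of them. They lie on at least $j/2$ rails, and hence on at least $j/6\ge J$ sides. The step is therefore crowded. ∎

## 10 More Analysis

**Lemma 10.1.** *For suitable constants $b,m,a$, the algorithm runs in expected time $\tilde O(n^{2-a/2})$.*

**Proof.** The graph $H$, the covers and the lists take $\tilde O(n^2\sqrt\varepsilon)$ time. Fix $i$ and write $K=K_i$. If $X$ is not heavy, then $X^+$ meets $O(K)$ rails and has $O(r_{i+1}/\delta)=O(K)$ points on each. So $|X^+|=O(K^2)$.

*Tame lists.* Each rail point lies in $\tilde O(1)$ cores. The cheap cores therefore satisfy
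$$\sum_X|\mathcal L_X|=\tilde O(n^{1+3/m}/R_i).$$
Also $K/R_i=n\varepsilon^{-O(1)}$ and $K\ge n^b$. By Lemma 7.1, the tame lists take total time
$$\tilde O(\varepsilon n^2)+n^{2+3/m-bc_1}\varepsilon^{-O(1)}.$$

*Other lists.* By Lemma 6.1, a list $\mathcal L_X$ that is not tame contains a triangle $T$ with a special point on its boundary within $K^{12}r_{i+1}$ of $o$. There are $\tilde O(n^{3/2}K^{16})$ pairs consisting of a special point and such a triangle.

Fix one pair. Since $T$ is listed, $X^+$ contains a rail point of $T$ within $O(K^{12}r_{i+1})$ of the special point. There are $O(K^{13})$ such rail points, and each lies in $\tilde O(1)$ clusters $X^+$. Each relevant $X^+$ has $O(K^2)$ points, and each of these is the point $o$ of $\tilde O(1)$ cores. So there are $\tilde O(n^{3/2})\,\mathrm{poly}(K)$ such cores in all, and each takes $\mathrm{poly}(K)$ time.

*Probes.* There are at most $n$ local steps. Each takes $\mathrm{poly}(K)$ time and $\mathrm{poly}(K)$ ray shooting queries. The total is $n^{1.8}\mathrm{poly}(K)$. The searches in $G$ and $G^*$ take time near-linear in their sizes.

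*Constants.* First choose $b$ so that the factors $\mathrm{poly}(K)$ above are at most $n^{0.1}$ whenever $K\le n^{2b}$. Next choose $m\ge9/(bc_1)$. Finally choose $a$ small enough for the requirements of Sections 6 and 8, and so that the factor $\varepsilon^{-O(1)}$ is at most $n^{bc_1/3}$ and $a\le\min(0.1,bc_1/3)$. Every term is then $\tilde O(n^{2-a/2})$. ∎

It remains to remove the assumption on the scale. The next lemma refers to the original input.

**Lemma 10.2.** *Consider the distances from $s$ to $t$ and to every vertex, edge and triangle, measured without obstacles. If $d(s,t)$ is finite, then one of these numbers $r$ satisfies $r\le d(s,t)=O(nr)$.*

**Proof.** Let $r$ be the largest of them that is at most $d(s,t)$, so that $r\ge|st|$. Stratify space by the open simplices of $\mathcal T$ and their complement. All positive critical values of $x\mapsto|x-s|$ on the strata are among the listed numbers.

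The points $s,t$ are connected in the free part of a ball about $s$ of radius slightly greater than $d(s,t)$. By Thom's first isotopy lemma [17], they remain connected when the radius shrinks to any value greater than $r$. A shortest path within such a ball, of radius at most $2r$, has $O(n)$ segments, each of length at most $4r$. ∎

**Theorem 10.1.** *There are an absolute constant $c>0$ and a randomized algorithm with the following property. Given disjoint polyhedral obstacles in $\mathbb R^3$ of total complexity $n$ and two points $s,t$, the algorithm runs in $O(n^{2-c})$ expected time. With high probability it returns a free path of length at most $(1+n^{-c})d(s,t)$, or correctly reports that no free path exists.*

**Proof.** Write $d=d(s,t)$. Run the algorithm with a length $L$ as the unit. By Lemmas 8.2 and 9.1, if $d\le L$, then with high probability it returns a free path of length $d+O(\varepsilon L\log n)$. Call the run successful if it returns a path of length at most $2L$. Success implies $d\le2L$, since every returned path is free.

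Sort the $O(n\log n)$ values $2^jr$, where $r\ge|st|$ is a number from Lemma 10.2 and $0\le j\le\log_2n+O(1)$. If $d$ is finite, one of them lies in $[d,2d]$. If the run with the largest value fails, report that there is no path.

Otherwise, binary search finds a successful value $L$ that is the smallest in the list or whose predecessor fails. A failing value is less than $d$, and the smallest value is $|st|\le d$. In either case $d/2\le L\le2d$. One more run, with unit $2L$, returns a path of length $(1+O(\varepsilon\log n))d$.

We made $O(\log n)$ runs. By Lemma 10.1, the theorem holds with $c=a/3$. ∎

**Corollary 10.1.1.** *For every $\eta\in(0,1)$, a $(1+\eta)$-approximate shortest path can be found with high probability in $O(n^{2-c}+\eta^{-O(1)})$ expected time.*

**Proof.** For $\eta\ge n^{-c}$ this is Theorem 10.1. Otherwise $n<\eta^{-1/c}$. Obtain the distance within a factor of two from the theorem, and then apply (T1). ∎

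## 11 Conclusions

We have shown that approximate Euclidean shortest paths among arbitrary disjoint polyhedral obstacles in $\mathbb R^3$ can be found in strongly subquadratic time. The exponent we obtain is only slightly below $2$, and determining the best exponent remains open. The bound $\tilde O(n^{3/2})$ on depth cycles, which is nearly tight, makes $3/2$ a natural next target. It would also be of interest to remove the randomization, and to find out whether similar layers exist among curved obstacles.

## References

1. P. K. Agarwal, B. Aronov, E. Ezra, M. J. Katz and M. Sharir. Intersection queries for flat semi-algebraic objects in three dimensions and related problems. arXiv:2203.10241.
2. P. K. Agarwal and J. Matoušek. On range searching with semialgebraic sets. *Discrete Comput. Geom.* 11, 1994.
3. P. K. Agarwal, R. Sharathkumar and H. Yu. Approximate Euclidean shortest paths amid convex obstacles. *Proc. SODA*, 2009.
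4. D. Aingworth, C. Chekuri, P. Indyk and R. Motwani. Fast estimation of diameter and shortest paths (without matrix multiplication). *SIAM J. Comput.* 28, 1999.
5. L. Aleksandrov, H. Djidjev, A. Maheshwari and J.-R. Sack. An approximation algorithm for computing shortest paths in weighted 3-d domains. arXiv:1102.3165.
6. B. Aronov and M. Sharir. Almost tight bounds for eliminating depth cycles in three dimensions. *Discrete Comput. Geom.* 59, 2018. arXiv:1512.00358.
7. T. Asano, D. Kirkpatrick and C. Yap. Pseudo approximation algorithms with applications to optimal motion planning. *Discrete Comput. Geom.* 31, 2004.
8. B. Awerbuch, B. Berger, L. Cowen and D. Peleg. Near-linear time construction of sparse neighborhood covers. *SIAM J. Comput.* 28, 1998.
9. M. de Berg. Removing depth-order cycles among triangles: an efficient algorithm generating triangular fragments. *Proc. FOCS*, 2017.
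10. P. B. Callahan and S. R. Kosaraju. Faster algorithms for some geometric graph problems in higher dimensions. *Proc. SODA*, 1993.
11. J. Canny and J. Reif. New lower bound techniques for robot motion planning problems. *Proc. FOCS*, 1987.
12. T. M. Chan. Triangulating a polygon with holes in optimal (deterministic) time. arXiv:2603.21617, 2026.
13. B. Chazelle. Convex partitions of polyhedra: a lower bound and worst-case optimal algorithm. *SIAM J. Comput.* 13, 1984.
14. J. Choi, J. Sellen and C.-K. Yap. Approximate Euclidean shortest paths in 3-space. *Internat. J. Comput. Geom. Appl.* 7, 1997.
15. K. L. Clarkson. Approximation algorithms for shortest path motion planning. *Proc. STOC*, 1987.
16. M. Elkin and O. Neiman. Hopsets with constant hopbound, and applications to approximate shortest paths. *SIAM J. Comput.* 48, 2019. arXiv:1605.04538.
17. M. Goresky and R. MacPherson. *Stratified Morse Theory*. Springer, 1988.
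18. S. Har-Peled. Constructing approximate shortest path maps in three dimensions. *SIAM J. Comput.* 28, 1999.
19. J. Hershberger and S. Suri. An optimal algorithm for Euclidean shortest paths in the plane. *SIAM J. Comput.* 28, 1999.
20. R. Inkulu, S. Kapoor and S. N. Maheshwari. A near optimal algorithm for finding Euclidean shortest path in polygonal domain. arXiv:1011.6481, 2010.
21. C. H. Papadimitriou. An algorithm for shortest-path motion in three dimensions. *Inform. Process. Lett.* 20, 1985.
22. M. S. Paterson and F. F. Yao. Efficient binary space partitions for hidden-surface removal and solid modeling. *Discrete Comput. Geom.* 5, 1990.
23. H. Wang. A new algorithm for Euclidean shortest paths in the plane. *J. ACM* 70, 2023. arXiv:2102.12589.
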